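\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Loc}{\mathfrak{L}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PD}{\operatorname{PD}}
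\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\mubar}{\overline{\mu}}

\title{Real Floer Theory and the Concordance of Cable Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no cable or iterated cable of a knot with Arf invariant one is smoothly slice, and that those of even winding number have infinite order in the concordance group. This answers Miyazaki's question on slice cables for all such knots. The proof compares the real Seiberg-Witten Floer theory of a cable with the ordinary Floer theory of surgeries on its companion. It also gives a complete cabling formula for the real Fr{\o}yshov invariants, in which the Heegaard Floer invariants $V_i$ of the companion appear.
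\end{abstract}
\maketitle

\section{Introduction}

Floer theories for $3$-manifolds with an involution have become a source of new results about knots and surfaces in dimension four. These \emph{real} theories include the monopole Floer homology of Li \cite{Li}, the Floer homotopy type of Konno, Miyazawa, and Taniguchi \cite{KMT1,KMT2}, and the real Heegaard Floer homology of Guth and Manolescu \cite{GM}. Real Seiberg-Witten theory is behind Miyazawa's exotic projective planes in $S^4$ \cite{Miyazawa} and the work of Kang, Park, and Taniguchi on cables of the figure-eight knot \cite{KPT1,KPT2}. The resulting invariants are hard to compute, and one of the goals set out in \cite{GM} is to reach them through Heegaard Floer theory. In this paper we do so for the real Fr{\o}yshov invariants of cables, by comparing the real theory of a cable with the ordinary theory of surgeries on its companion. The comparison is fine enough to detect a classical invariant of the companion which cabling appears to destroy.

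Let $\cC$ be the smooth concordance group, and let $K_{p,q}$ be the $(p,q)$-cable of a knot $K\subset S^3$, where $p\geq 2$ is the winding number. If $K$ is slice, then so is $K_{p,1}$. Miyazaki asked whether a cable of a non-slice knot can ever be slice \cite[Question 3]{Miyazaki}; see also \cite[Conjecture 1]{KP}. Even the simplest obstruction to sliceness is lost in the cable: when $p$ is even, $\Arf(K_{p,1})=0$ for every $K$. For the figure-eight knot, these even cables are algebraically slice and bound disks in rational homology balls. Miyazaki proved that they are not ribbon, which made them candidate counterexamples to the slice-ribbon conjecture.

The figure-eight case has been settled in stages. Hom, Kang, Park, and Stoffregen proved that its odd cables have infinite order \cite{HKPS}. Dai, Kang, Mallick, Park, and Stoffregen dealt with the $(2,1)$-cable \cite{DKMPS}, and Kang, Park, and Taniguchi with the other even cables \cite{KPT1,KPT2}; see also \cite{ACMPS,Hakamada}. These arguments extend to some other companions, but they need either a specific form of the involutive knot Floer complex, as in \cite{DKMPS,KP}, or a specific way of twisting the knot into a slice knot, as in \cite{ACMPS,KPT2}. Our main result is that the Arf invariant alone suffices.

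\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot with $\Arf(K)=1$. Then no iterated cable $K_{p_1,q_1;\dots;p_s,q_s}$ is smoothly slice. If at least one $p_i$ is even, then the iterated cable has infinite order in $\cC$.
\end{theorem}

This is a consequence of the following statement, which shows that the obstruction survives any further satellite operation of nonzero winding number.

\begin{theorem}\label{thm:satellite}
Let $K$ be a knot with $\Arf(K)=1$, let $p$ be even, and let $P$ be any pattern with nonzero winding number. Then $P(K_{p,q})\mathbin{\#}-P(T_{p,q})$ has infinite order in $\cC$. In particular, $K_{p,q}$ is never concordant to $T_{p,q}$.
\end{theorem}

For the $(2,1)$-cable of the figure-eight knot and patterns of odd winding number, this is due to Miyazawa, Park, and Taniguchi \cite{MPT}.

As in \cite{KPT2}, we use the branched covers $\Sigma_{2^k}(K)$ with the deck transformation of order two. Let $\delta_R^{(k)}(K)$ be the real Fr{\o}yshov invariant of this real manifold, in its unique spin structure. Thus $\delta_R^{(1)}$ is the concordance homomorphism $\delta_R$ of \cite{KMT2}. Its behavior under satellites of odd winding number was determined in \cite{MPT}, where the even case was left open. We settle this for all cables and all $k$. The answer involves the integers $V_0(K)\geq V_1(K)\geq\dots\geq 0$ that govern the Heegaard Floer correction terms of surgeries on $K$ \cite{NW}.

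\begin{theorem}\label{thm:formula}
Let $K$ be any knot, let $q>0$, and let $2^v$ be the largest power of two dividing $p$. Then, for every $k\geq 1$,
\[
\delta_R^{(k)}(K_{p,q})-\delta_R^{(k)}(T_{p,q})=
\begin{cases}
2^v\,\delta_R^{(k-v)}(K) & \text{if } v<k,\\
-2^{k-1}\,V_0(K) & \text{if } v=k,\\
-2^{k-1}\,V_{\lfloor (p+q)/2p\rfloor}(K) & \text{if } v>k.
\end{cases}
\]
\end{theorem}

The case $q<0$ follows by taking mirrors. The closest earlier result for even cables is due to Lipshitz and Ozsv\'ath \cite{LO}, who use bordered methods to compute the hat version of real Heegaard Floer homology for $(2,1)$-cables.

Let us describe the argument for the $(2,1)$-cable. If an involution exchanges two copies of a manifold $Y$, then its real Floer theory is the ordinary Floer theory of $Y$, with the $\Pin(2)$ symmetry restricted to $\Z/4$. Moreover, real Fr{\o}yshov inequalities only require definiteness of the anti-invariant part of the intersection form. Using these two facts, we construct $\Z/4$-equivariant local maps
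\begin{equation}\label{eq:intro}
\SWF(S^3_{1/3}(K))\longrightarrow \SWF_R(K_{2,1})\longrightarrow \SWF(S^3_{1}(K)).
\end{equation}
The second map comes from an indefinite cobordism, so the real structure is essential here. If $K_{2,1}$ is slice, we get a local map $S^0\to \SWF(S^3_1(K))$. An adjunction relation in the ordinary theory then produces a local map in the other direction, at the level of chain complexes. Together, these force Manolescu's invariant $\beta(S^3_1(K))$ to vanish. Its parity is $\Arf(K)$.

Several questions remain. We do not answer Miyazaki's question for all knots of Arf invariant zero, although Remark~\ref{rem:beyond} gives an obstruction there too. We do not prove that odd cables have infinite order. Finally, our proofs take place in Seiberg-Witten theory; we expect the Fr{\o}yshov-type invariants anticipated in \cite{GM} to satisfy Theorem~\ref{thm:formula} as well.

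\subsection*{Outline.} In Section~\ref{sec:local} we set up a group of local equivalence classes which receives both ordinary and real Floer invariants. In Section~\ref{sec:surgeries} we study the classes of surgeries and relate them to the Arf invariant. In Section~\ref{sec:cables} we construct the real cobordisms for cables and satellites, and prove Theorem~\ref{thm:formula}. Section~\ref{sec:concordance} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:satellite}, and Section~\ref{sec:examples} gives examples.

Throughout, manifolds are smooth and oriented, $\F=\Z/2$, and equivariant cohomology has coefficients in $\F$. We write $O$ for the unknot, $E(K)$ for the exterior of $K$, and $-K$ for its reversed mirror.

\section{Local equivalence classes}\label{sec:local}

\subsection{The set-up}
Let $G=\Pin(2)=S^1\cup jS^1$, and let $H\cong \Z/4$ be the subgroup generated by $j$. We have
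\begin{gather*}
H^*(BG)=\F[\sQ,\sV]/(\sQ^3),\qquad H^*(BH)=\F[\sQ,\sU]/(\sQ^2),\\
H^*(BS^1)=\F[\sU],\qquad H^*(B\{\pm1\})=\F[\sv],
\end{gather*}
where $\sQ,\sv,\sU,\sV$ have degrees $1,1,2,4$. Under restriction, $\sV\mapsto \sU^2$ and $\sU\mapsto\sv^2$.

Consider bounded chain complexes of finitely generated $\F[H]$-modules, graded by a coset of $\Z$ in $\Q$. Morphisms are taken in the derived category, and tensor products are over $\F$. Let $\F\sh{d}$ be the trivial module in degree $d$, so that the Borel cohomology of a complex is $H^d_H(C)=\Hom(C,\F\sh{d})$. The quotient of the derived category by the perfect complexes is the \emph{stable category}.

\begin{definition}
A complex is \emph{of type SWF} if it is isomorphic to some $\F\sh{d}$ in the stable category. A morphism is \emph{local} if it becomes an isomorphism in the stable category. We write $C\leq C'$ if there is a local morphism $C\to C'$. Let $\Loc$ be the set of complexes of type SWF, where $C$ and $C'$ are identified if $C\leq C'\leq C$.
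\end{definition}

For example, a morphism $\F\sh{s}\to\F\sh{d}$ is local exactly when it is a power of $\sU$. Tensor products of local morphisms are local. A complex of type SWF is invertible in the stable category, so the evaluation $C^*\otimes C\to \F$ and the coevaluation $\F\to C\otimes C^*$ are local. Therefore $\Loc$ is a partially ordered abelian group, which we write additively. It is a chain level version of the local equivalence group in \cite{KMT2}. We denote the class of $\F\sh{d}$ by $\sh{d}$.

For $C$ of type SWF, the $\F[\sv]$-module $H^*_{\{\pm1\}}(C)$ has rank one. Let $2\delta(C)$ be the least degree of a nontorsion element. By the K\"unneth formula over $\F[\sv]$, this gives a homomorphism
\[
\delta\colon \Loc\to\Q,\qquad \delta(\sh{d})=d/2.
\]
It preserves the order, because local morphisms pull back nontorsion classes to nontorsion classes.

\subsection{Spin three-manifolds}\label{sec:spin}
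Let $(Y,\s)$ be a spin rational homology sphere. Its Floer spectrum $\SWF(Y,\s)$ is a formal desuspension of a finite $G$-CW complex $X$, such that $X^{S^1}$ is a representation sphere up to equivariant homotopy and $G$ acts freely on $X\smallsetminus X^{S^1}$ \cite{Man03,Man16}. We always shift degrees according to the formal desuspension. The reduced chain complex of $X$ as an $H$-space is of type SWF, and the inclusion of $X^{S^1}$ is local. We denote its class by
\[
[Y,\s]\in\Loc,
\]
dropping $\s$ when it is unique. Let $\theta$ be the Thom class of $X^{S^1}$. We will use the following facts.

\begin{enumerate}
\item[(S1)] By duality, $[-Y,\s]=-[Y,\s]$; see \cite{Man16}.

\item[(S2)] Since $\tH^*_{\{\pm1\}}(X)=\tH^*_{S^1}(X)\otimes_{\F[\sU]}\F[\sv]$, the number $\delta([Y,\s])$ is the Fr{\o}yshov invariant $\delta(Y,\s)$. The equivalence with monopole and Heegaard Floer homology gives $\delta(Y,\s)=d(Y,\s)/2$ and $\tH_*(X;\F)\cong\widehat{\mathit{HF}}(Y,\s)$; see \cite{LM} and the references there. In particular, $[Y,\s]=\sh{2\delta(Y,\s)}$ if $Y$ is an L-space.

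\item[(S3)] Manolescu's invariant $\beta$ is defined so that $2\beta(Y,\s)+1$ is the least degree of a class in $\tH^*_G(X)$ whose restriction to $X^{S^1}$ has the form $\sQ\sV^i\theta$. It changes sign under orientation reversal, and modulo $2$ it is minus the Rokhlin invariant \cite{Man16}.

\item[(S4)] Suppose $Y$ bounds a plumbing $\Pi$ of spheres along a tree. The \emph{Wu class} $w$ is the unique sum of distinct vertex classes whose mod $2$ reduction is dual to the relative class $w_2(\Pi,\s)$. The number $\mubar(Y,\s)=(\sigma(\Pi)-w\cdot w)/8$ is independent of $\Pi$ \cite{Neumann}. For a lens space, $\delta(Y,\s)=-\mubar(Y,\s)$ \cite{Stipsicz,Ue}.
\end{enumerate}

\subsection{Real three-manifolds}
Let $M$ be a $\Z/2$-homology sphere, and let $\tau$ be an orientation-preserving involution whose fixed set is a knot. There are two lifts $\pm\tilde\tau$ to the spin structure, and they square to $-1$. Hence $I=j\tilde\tau$ and $-I$ are involutions of the Seiberg-Witten configuration space that commute with $j$. They are anti-linear on spinors and act as $-\tau^*$ on forms. Restricting Manolescu's construction to their fixed points gives the real Floer spectra $\SWF(M)^{\pm I}$ of \cite{KMT1,KMT2}. These are formal desuspensions of finite $H$-complexes, on which $H$ acts freely away from a sphere fixed by $-1$. They therefore have classes in $\Loc$.

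Multiplication by $i$ identifies the two spectra, up to the automorphism $j\mapsto j^{-1}$ of $H$. To avoid choosing between them, we set
\[
R(M,\tau)=[\SWF(M)^{I}]+[\SWF(M)^{-I}]\in\Loc.
\]
Then $\delta(R(M,\tau))=2\delta_R(M,\tau)$, where $\delta_R$ is the real Fr{\o}yshov invariant of \cite{KMT2}.

If $M$ is a lens space and $\tau$ preserves a round metric, then the Conley index is a representation sphere. Each real spectrum is then a sphere of half the formal dimension of $\SWF(M)$, so
\begin{equation}\label{eq:lens}
R(M,\tau)=\sh{2\delta(M)}=\sh{-2\mubar(M)}.
\end{equation}

We also need disconnected manifolds. Let $M$ be a disjoint union of rational homology spheres, with an involution $\tau$ and an invariant spin structure $\s$. Suppose that each component preserved by $\tau$ is of the kind considered above. Define
\[
R(M,\tau)=\sum_{\tau(Y)=Y}R(Y,\tau)+\sum_{\tau(Y)\neq Y}[Y,\s],
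\]
where the sums run over the components $Y$ of $M$.

\begin{proposition}\label{prop:cobordism}
Let $W$ be a connected spin cobordism from $M_0$ to $M_1$, with $H_1(W;\F)=0$. Let $\tau$ be an involution of $W$ whose fixed set is non-empty and of codimension $2$, and which restricts to involutions of $M_0$ and $M_1$ as above. If the intersection form is negative definite on the $(-1)$-eigenspace of $\tau_*$ in $H_2(W;\Q)$, then
\[
R(M_0,\tau)+\sh{-\sigma(W)/4}\leq R(M_1,\tau).
\]
If it is positive definite on that eigenspace, then the opposite inequality holds.
\end{proposition}

\begin{proof}
The second statement follows from the first by reversing the orientation of $W$. The first comes from the real Bauer-Furuta map of \cite{KMT1,KMT2}. We review the construction, in order to account for the components that are exchanged by $\tau$.

Choose an invariant metric which is a product near the boundary. The spin structure on $W$ is unique, so $\tau$ lifts to it. The lift squares to $-1$ because the fixed set has codimension $2$, and we define $I$ as before. The relative Bauer-Furuta invariant is obtained by finite dimensional approximation of the Seiberg-Witten map in double Coulomb gauge \cite{Man03,Khandhawit}. This allows disconnected boundary, with $\SWF$ of a disjoint union being the smash product. The result is a stable $G$-map
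\[
\Sigma^{-\frac{\sigma(W)}{16}\mathbb{H}}\,\SWF(M_0)\longrightarrow \Sigma^{H^+(W)}\,\SWF(M_1).
\]
Since $b_1(W)=0$, on reducibles it is induced by a linear injection with cokernel $H^+(W)$.

The gauge conditions, the spectral projections, and the Seiberg-Witten map all commute with $I$. We may therefore run the construction on $I$-invariant configurations. This halves the dimension of every space of spinors, and replaces $H^+(W)$ by its anti-invariant part, which is zero. We obtain an $H$-map which is an equivalence on reducibles. It induces a local morphism, with a degree shift of $-\sigma(W)/8$ in the domain.

Now consider a pair of distinct components $Y$ and $\tau(Y)$. An $I$-invariant configuration on their union is determined by its restriction to $Y$, which is arbitrary. Restriction commutes with $j$ and identifies the approximate flows. The formal desuspension for the pair is twice that for $Y$, and passing to $I$-invariants halves it. Thus the pair contributes one copy of $\SWF(Y,\s)$, viewed as an $H$-spectrum. (Compare \cite{KPT3}, where such a doubling is also used.) Adding the inequalities for $I$ and $-I$ gives the result.
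\end{proof}

\begin{definition}
For $k\geq 1$, let $\Phi_k(K)=R(\Sigma_{2^k}(K),\tau)$, where $\tau$ is the deck transformation of order two.
\end{definition}

\begin{corollary}
The map $\Phi_k\colon\cC\to\Loc$ is a well-defined homomorphism, and $\delta\circ\Phi_k=2\delta_R^{(k)}$.
\end{corollary}

\begin{proof}
The $2^k$-fold cover branched along a concordance is a $\Z/2$-homology cobordism. An equivariant $1$-handle gives a cobordism from $\Sigma_{2^k}(K)\sqcup\Sigma_{2^k}(K')$ to $\Sigma_{2^k}(K\# K')$. In both cases $H_1$ and $H_2$ vanish with $\F$ coefficients, so both inequalities of Proposition~\ref{prop:cobordism} apply.
\end{proof}

\section{Surgeries and the Arf invariant}\label{sec:surgeries}

This section is about ordinary Floer theory.

\subsection{Changing the group}
The next two lemmas are variants of known comparisons between $S^1$-, $\Z/4$-, and $\Pin(2)$-equivariant Floer homology; see \cite[Section 2]{HM} and \cite{Stoffregen}. We prove them in the form we need. Let $(Y,\s)$ and $X$ be as in Section~\ref{sec:spin}.

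\begin{lemma}\label{lem:invariant}
If there is a $\sU$-nontorsion class $u\in \tH^d_{S^1}(X)$ with $j^*u=u$, then $[Y,\s]\leq\sh{d}$.
\end{lemma}

\begin{proof}
Let $\tilde\R$ be the sign representation of $G/S^1$, and let $E_1=\tilde\R^2$. Let $E_2$ be the plane on which $e^{it}$ acts as rotation by $2t$ and $j$ acts as a reflection. Its unit circle is $S(E_2)=G/H$. The sum $\tilde\R\oplus E_2$ is the restriction of the adjoint representation of $SU(2)$, so it has $w_1=w_2=0$. Hence
\[
w_2(E_2)=\sQ^2=w_2(E_1).
\]
By the Thom isomorphism, $\tH^*_G(X\wedge S(E_i)_+)$ is the cohomology of the cone of cup product with a cocycle on $BG$ representing $w_2(E_i)$. Cohomologous cocycles give isomorphic cones. We get an isomorphism
\[
\tH^*_G(X\wedge S(E_1)_+)\cong \tH^*_G(X\wedge S(E_2)_+)=\tH^*_H(X),
\]
which is natural in the $G$-space $X$.

The circle $S(E_1)$ has one $0$-cell and one $1$-cell, both of type $G/S^1$. This gives a natural exact sequence
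\[
\tH^d_G(X\wedge S(E_1)_+)\longrightarrow \tH^d_{S^1}(X)\xrightarrow{\ 1+j^*\ }\tH^d_{S^1}(X).
\]
Lift $u$ to the first group, and let $z\in\tH^d_H(X)$ correspond to the lift. Since $u$ is nontorsion, it restricts to $\sU^i\theta$ on $X^{S^1}$ for some $i\geq 0$. By naturality, the restriction of $z$ to $X^{S^1}$ is nonzero. For degree reasons it is also $\sU^i\theta$. Therefore $z$ is a local morphism to $\F\sh{d}$.
\end{proof}

\begin{lemma}\label{lem:beta}
If $[Y,\s]\leq\sh{d}$, then $\beta(Y,\s)\leq d/2$. If $[Y,\s]=\sh{d}$, then $\beta(Y,\s)=d/2$.
\end{lemma}

\begin{proof}
A local morphism is a class $z\in\tH^d_H(X)$ that restricts to $\sU^i\theta$ for some $i\geq 0$. The circle bundle $BH\to BG$ gives a Gysin map $\pi_!\colon\tH^*_H(X)\to\tH^{*-1}_G(X)$, which is natural and $H^*(BG)$-linear. The class $\sU\in H^2(BH)$ is not a restriction from $BG$, so exactness of the Gysin sequence gives $\pi_!(\sU)=\sQ$.

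Choose $e\in\{0,1\}$ so that $i+e$ is odd. Then $\pi_!(\sU^ez)$ has degree at most $d+1$, and it restricts to $\sQ\sV^{(i+e-1)/2}\theta$. By (S3), we have $2\beta(Y,\s)\leq d$. For the second statement, apply the first to both $Y$ and $-Y$.
\end{proof}

\subsection{The class of a surgery}\label{sec:class}
Let $a,b$ be coprime positive integers, with $b$ odd. If $a$ is odd, let $\s$ be the unique spin structure on $S^3_{a/b}(K)$. If $a$ is even, let $\s$ be the one that agrees with the spin structure of $S^3$ on $E(K)$. Define
\[
y_{a/b}(K)=[S^3_{a/b}(K),\s]-[S^3_{a/b}(O),\s]\in\Loc.
\]

Write $a/b=c_1-1/(c_2-\dots-1/c_m)$, with $c_1\geq 1$ and $c_i\geq 2$ for $i>1$. Then $S^3_{a/b}(K)$ bounds a positive definite manifold $X(K)$, obtained from $B^4$ by attaching $2$-handles along $K$ and a chain of unknots, with framings $c_1,\dots,c_m$. Let $x_1,\dots,x_m$ be the corresponding homology classes. Let
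\[
w=\sum_{i\in A}x_i
\]
be the class of the characteristic sublink of $\s$. Since $w\cdot x_i\equiv c_i \pmod 2$, each element of $A$ has an even number of neighbors in $A$. Hence $A$ contains no two consecutive indices.

If $a$ is even, then $1\notin A$ by our choice of $\s$. If $a$ is odd, then $1\in A$. Indeed, in that case the form is unimodular over $\Z_{(2)}$, and the dual basis vector $x_1^*$ satisfies $w\cdot x_1^*\equiv x_1^*\cdot x_1^*=b/a\equiv 1\pmod 2$.

The Rokhlin invariant is $(m-w\cdot w)/8$ plus the Arf invariant of the characteristic sublink \cite[Chapter XI]{Kirby}. This sublink is a split union of unknots and possibly $K$. From (S3) we conclude that
\begin{equation}\label{eq:rokhlin}
\beta(S^3_{a/b}(K),\s)-\beta(S^3_{a/b}(O),\s)\equiv a\cdot\Arf(K)\pmod 2.
\end{equation}

\begin{lemma}\label{lem:delta}
We have $\delta(y_{a/b}(K))=-V_0(K)$ if $a$ is odd, and $\delta(y_{a/b}(K))=-V_{\lfloor (a+b)/2b\rfloor}(K)$ if $a$ is even.
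\end{lemma}

\begin{proof}
The $\SpinC$-structures on $S^3_{a/b}(K)$ are labeled by $i\in\Z/a$, in a way that is independent of $K$, and conjugation is $i\mapsto b-1-i$. The formula of Ni and Wu \cite[Proposition 1.6]{NW} reads
\[
\delta(S^3_{a/b}(K),i)-\delta(S^3_{a/b}(O),i)=-\max\bigl\{V_{|\lfloor i'/b\rfloor|}(K)\;:\; i'\equiv i \bmod a\bigr\}.
\]
The self-conjugate label $(b-1)/2$ gives $-V_0(K)$. This settles the case of odd $a$.

For even $a$ there is a second self-conjugate label, $(a+b-1)/2$, which gives $-V_{\lfloor (a+b)/2b\rfloor}(K)$. If $a<b$, the two answers agree. If $a>b$, we determine the label of $\s$ by taking $K$ to be the right-handed trefoil. The surgery is then an L-space, so $\beta=\delta$ by (S2) and Lemma~\ref{lem:beta}. By \eqref{eq:rokhlin}, the integer $\delta(y_{a/b}(K))$ is even. Since the trefoil has $V_0=1$, the label of $\s$ must be the second one.
\end{proof}

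\subsection{An adjunction relation}
The following is the step where we use that $K$ is a knot in $S^3$. The relation \eqref{eq:adjunction} in the proof is an adjunction relation for spheres, of the kind used in \cite{DSS}.

\begin{proposition}\label{prop:negative}
Suppose that $a$ and $b$ are odd and $V_0(-K)=0$. Then $y_{a/b}(K)\leq 0$.
\end{proposition}

\begin{proof}
Let $Y=S^3_{a/b}(K)$ and $Y'=S^3_{-1}(K)$. We have $\delta(Y')=V_0(-K)=0$. By (S4),
\[
\delta_0:=\delta(S^3_{a/b}(O))=(w\cdot w-m)/8,
\]
where $w\cdot w$ is computed in $X(K)$. By Lemma~\ref{lem:invariant}, it suffices to find a $j$-invariant nontorsion class of degree $2\delta_0$ in $\tH^*_{S^1}(\SWF(Y))$.

Removing a ball from the $0$-handle of $-X(K)$ gives a negative definite cobordism $Z_1$ from $Y$ to $S^3$. Let $Z_2$ be the $2$-handle cobordism from $S^3$ to $Y'$, and let $Z=Z_1\cup Z_2$. The cores of the two handles attached along $K$ fit together to form a sphere $S_1\subset Z$ of square $-c_1-1$. For $i>1$, the class $x_i$ is represented by a sphere $S_i\subset Z_1$. Spheres with non-consecutive indices are disjoint. Since $1\in A$, the union
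\[
S=\bigcup_{i\in A}S_i
\]
is a characteristic surface in the simply connected manifold $Z$. Let $\ft$ be the $\SpinC$-structure with $c_1(\ft)=\PD[S]$. It restricts to the spin structures on $Y$ and $Y'$.

Let $F_{\ft}$ be the map on $S^1$-equivariant cohomology induced by the Bauer-Furuta invariant of $(Z,\ft)$. It does not depend on how we identify $\ft|_{\partial Z}$ with the spin structures, because the gauge groups of $Y$ and $Y'$ are connected. The quantity $(c_1(\ft)^2+b_2)/8$ equals $-\delta_0$ on $Z_1$ and $0$ on $Z_2$. By the gluing theorem \cite{Man07,KLS}, the map $F_{\ft}$ is thus a composition
\[
\tH^*_{S^1}(\SWF(Y'))\xrightarrow{\ F_2\ }\F[\sU]\xrightarrow{\ F_1\ }\tH^{*+2\delta_0}_{S^1}(\SWF(Y)).
\]
Both $F_1$ and $F_2$ become isomorphisms after inverting $\sU$, as the cobordisms are negative definite. In particular, $u=F_1(1)$ is nontorsion of degree $2\delta_0$.

We claim that
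\begin{equation}\label{eq:adjunction}
F_{\ft}=F_{\bar{\ft}}.
\end{equation}
The structures $\ft$ and $\bar\ft$ differ by $\PD[S]$, so they agree outside tubular neighborhoods $\nu(S_i)$, $i\in A$. Each $\nu(S_i)$ is negative definite with lens space boundary. Its Bauer-Furuta invariants for $\ft$ and $\bar\ft$ are therefore maps between the same two representation spheres, and both are equivalences on fixed points. Each takes one Thom class to a power of $\sU$ times the other, with the exponent determined by the degrees. So they induce the same map on Borel cohomology, also after smashing with other spaces. Gluing these neighborhoods to their complement \cite{Man07,KLS} proves \eqref{eq:adjunction}.

Since $\delta(Y')=0$, there is a nontorsion class $\xi\in\tH^0_{S^1}(\SWF(Y'))$. The class $j^*\xi$ is also nontorsion, so $F_2(\xi)=F_2(j^*\xi)=1$. Using conjugation symmetry and then \eqref{eq:adjunction}, we obtain
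\[
j^*u=j^*F_{\ft}(\xi)=F_{\bar\ft}(j^*\xi)=F_{\ft}(j^*\xi)=F_1(1)=u.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:arf}
Suppose that $a$ and $b$ are odd, $V_0(-K)=0$, and $0\leq N\cdot y_{a/b}(K)$ for some integer $N\geq 1$. Then $y_{a/b}(K)=0$ and $\Arf(K)=0$.
\end{corollary}

\begin{proof}
Write $y=y_{a/b}(K)$. Proposition~\ref{prop:negative} gives $y\leq 0$, so $0\leq Ny\leq y\leq 0$. Thus $S^3_{a/b}(K)$ has the same class $\sh{2\delta_0}$ as the lens space $S^3_{a/b}(O)$. By Lemma~\ref{lem:beta} they have the same $\beta$ invariant, and \eqref{eq:rokhlin} gives $\Arf(K)=0$.
\end{proof}

\section{Cables and satellites}\label{sec:cables}

Fix $n=2^k$ with $k\geq 1$. We first treat cables whose winding number is divisible by $n$. Write $p=nl$, and let $q>0$ be coprime to $p$. Choose $\epsilon\in\{\pm1\}$ and positive integers $a,b$ such that
\begin{equation}\label{eq:slope}
pa-qb=\epsilon,\qquad a\equiv l\pmod 2.
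\end{equation}
Both $q$ and $b$ are odd. Adding $(q,p)$ to $(a,b)$ preserves the first condition and changes the parity of $a$. Hence, for either sign $\epsilon$, there are solutions with $a/b$ arbitrarily close to $q/p$.

\subsection{The cobordism}
Let $T=\partial\nu(K)$, with longitude $\lambda$ and meridian $\mu$. The solid torus $\nu(K)$ has a Seifert fibration with one singular fiber $K$, and with regular fiber $f=p\lambda+q\mu$ on $T$. We take $K_{p,q}$ to be a regular fiber in the interior.

Attach a $2$-handle to $S^3\times[0,1]$ along the curve
\[
\gamma=b\lambda+a\mu\subset T,
\]
using the framing given by $T$. This compresses $T$ to a separating sphere, along which we attach a $3$-handle. We obtain a cobordism $W$ from $S^3$ to $S^3_{a/b}(K)\sqcup L$, where $L$ is the filling of $\nu(K)$ along $\gamma$. Since $\gamma\cdot f=\pm1$, the fibration extends to $L$ with no new singular fiber. Therefore $L$ is a lens space of odd order $b$, and $K_{p,q}\subset L$ is the core of a Heegaard solid torus.

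Every loop in $E(K)$ has linking number with $K_{p,q}$ divisible by $p$. Hence the branched cover decomposes as
\[
M=\Sigma_n(K_{p,q})=B\cup E(K)_1\cup\dots\cup E(K)_n,
\]
where $B$ is the preimage of $\nu(K)$ and the $E(K)_i$ are copies of $E(K)$. We write $T_i,\lambda_i,\mu_i,f_i,\gamma_i$ for the lifts to the $i$th copy.

The linking number of $K_{p,q}$ with a regular fiber is $pq\equiv 0 \pmod n$, so the fibration lifts to $B$. Its linking number with $K$ is $q$, which generates $\Z/n$. Thus the base of $B$ is an $n$-fold cyclic cover of the disk, totally branched at two points and trivial on the boundary. This is a sphere with $n$ holes. The only fiber of $B$ that can be singular is the one over $K$.

The cover extends to a cover $\tW$ of $W$, branched along $K_{p,q}\times[0,1]$. It is a cobordism
\[
\tW\colon\ M\longrightarrow \tL\ \sqcup\ \coprod_{i=1}^n S^3_{a/b}(K),
\]
built from $2$-handles along the $\gamma_i$ and $3$-handles along separating spheres. In particular, $H_1(\tW;\F)=0$. The involution $\tau$ exchanges the copies of $S^3_{a/b}(K)$ in pairs. The manifold $\tL$ is a lens space of odd order, and $\tau$ acts on both of its Heegaard solid tori by rotations, so \eqref{eq:lens} applies to it. Note that $\tL$ does not depend on $K$.

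\begin{lemma}\label{lem:form}
The cobordism $\tW$ is spin, and induces the spin structure $\s$ of Section~\ref{sec:class} on each copy of $S^3_{a/b}(K)$. Its signature does not depend on $K$. On the $(-1)$-eigenspace of $\tau_*$, its intersection form is definite of sign $-\epsilon$.
\end{lemma}

\begin{proof}
Since $M$ is a $\Z/2$-homology sphere, the form on $H_2(\tW;\Z_{(2)})$ is given by the linking matrix $\Lambda_{ii'}=\operatorname{lk}(\gamma_i,\gamma_{i'}^+)$, where $\gamma_{i'}^+$ is the push-off into $E(K)_{i'}$. A Seifert surface in $E(K)_i$ shows that $\operatorname{lk}(\lambda_i,\gamma_{i'}^+)$ equals $a$ if $i=i'$, and $0$ otherwise.

The cycle $\sum\mu_i$ bounds in $B$. Therefore $(1,\dots,1)$ is an eigenvector of $\Lambda$ with eigenvalue $ab$. If $\sum t_i=0$, then $\sum t_if_i$ bounds in $B$. Since
\[
\gamma=\frac aq\,f+\Bigl(b-\frac{pa}q\Bigr)\lambda\quad\text{in } H_1(T;\Q),
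\]
such a vector $(t_1,\dots,t_n)$ has eigenvalue $a(b-pa/q)=-\epsilon a/q$. Anti-invariant vectors have sum zero. This proves the last two claims.

The diagonal entries of $\Lambda$ are all equal, by symmetry. Computing the trace, we find
\begin{equation}\label{eq:diagonal}
\Lambda_{ii}=ab-\frac{(n-1)\,l\,a^2}{q}\equiv a(b+l)\pmod 2.
\end{equation}
This is even by \eqref{eq:slope}. As $H_1(\tW;\F)=0$, it follows that $\tW$ is spin.

It remains to identify the spin structure on the surgeries when $a$ and $l$ are even. The computation leading to \eqref{eq:diagonal} works for any simple closed curve on $T$. Applied to $\mu$, it shows that the framing of $\mu_i$ given by $T_i$ is even in $M$, as it is in $S^3$. Hence the spin structures of $M$ and $S^3$ agree on $E(K)_i$.
\end{proof}

The next lemma says that no information is lost in the degree shift.

\begin{lemma}\label{lem:sharp}
We have $\,n\,\mubar(S^3_{a/b}(O),\s)+\mubar(\tL)=\mubar(\Sigma_n(T_{p,q}))+\sigma(\tW)/8$.
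\end{lemma}

\begin{proof}
Take $K=O$. The fibration of $B$ extends over the solid tori $E(O)_i$, so $M=\Sigma_n(T_{p,q})$ bounds a star-shaped plumbing $\Pi$ of spheres. We can choose $\Pi$ with one leg for each $E(O)_i$, and at most one further leg. The torus $T_i$ is then the circle bundle over a circle in the central sphere $S$, which encloses the point where the $i$th leg is attached.

Let $\Pi'$ be the union of $\Pi$ and the $2$-handles of $\tW$. Since $\gamma_i\cdot f_i=\pm1$, the curve $\gamma_i$ is a section of the circle bundle $T_i$. Thus the core of the $i$th handle extends radially to a disk with boundary on $S$. The framing given by $T_i$ is the one needed to compress $S$ along this disk. Doing so for all $i$ splits $S$ into $n+1$ disjoint spheres. (In a Kirby diagram, we slide the central unknot over each $\gamma_i$.) This identifies $\Pi'$ with a boundary connected sum of $n+1$ linear plumbings, bounded by $\tL$ and by the $n$ copies of $S^3_{a/b}(O)$. The class $[S]$ becomes the sum of the $n+1$ new vertex classes, and the other vertices are unchanged.

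Let $w$ be the Wu class of $\Pi$. Because $\tW$ is spin, the image of $w$ in $\Pi'$ is dual modulo $2$ to the relative $w_2$ of $\Pi'$, for the boundary spin structure induced by $\tW$. This image is still a sum of distinct vertex classes. It is therefore the sum of the Wu classes of the linear plumbings. The lemma now follows from $\sigma(\Pi')=\sigma(\Pi)+\sigma(\tW)$ and (S4).
\end{proof}

\begin{theorem}\label{thm:comparison}
Suppose that $2^k$ divides $p$ and $q>0$. Let $(a_+,b_+)$ and $(a_-,b_-)$ satisfy \eqref{eq:slope} with $\epsilon=1$ and $\epsilon=-1$, respectively. Then, for every knot $K$,
\[
2^k\,y_{a_-/b_-}(K)\ \leq\ \Phi_k(K_{p,q})-\Phi_k(T_{p,q})\ \leq\ 2^k\,y_{a_+/b_+}(K).
\]
Moreover, $\Phi_k(T_{p,q})=\sh{-2\mubar(\Sigma_{2^k}(T_{p,q}))}$.
\end{theorem}

\begin{proof}
Write $\mubar_0=\mubar(\Sigma_n(T_{p,q}))$. By \eqref{eq:lens}, (S2), (S4), and Lemma~\ref{lem:sharp}, the class of the outgoing end of $\tW$ is
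\[
n\,[S^3_{a/b}(K),\s]+R(\tL,\tau)=n\,y_{a/b}(K)+\sh{-2\mubar_0-\sigma(\tW)/4}.
\]
By Lemma~\ref{lem:form}, we can apply Proposition~\ref{prop:cobordism} for either sign of $\epsilon$. The signature terms cancel, and we get
\[
n\,y_{a_-/b_-}(K)\ \leq\ \Phi_k(K_{p,q})-\sh{-2\mubar_0}\ \leq\ n\,y_{a_+/b_+}(K).
\]
Taking $K=O$ shows that $\Phi_k(T_{p,q})=\sh{-2\mubar_0}$.
\end{proof}

\begin{remark}
These inequalities come from maps of spectra, constructed separately for $I$ and $-I$. For $(p,q)=(2,1)$ we can take the slopes $1/3$ and $1$, and we obtain the maps \eqref{eq:intro}.
\end{remark}

\subsection{Other winding numbers}
If $n$ does not divide the winding number, there is a formula for arbitrary patterns. For $k=1$ it follows from the main theorem of \cite{MPT}. Our proof uses a branched version of the standard cobordism associated to a satellite; compare \cite[Section 2]{CFHH}.

\begin{proposition}\label{prop:satellite}
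Let $P$ be a pattern with winding number $\omega\neq0$, and let $2^v$ be the largest power of two dividing $\omega$. If $k>v$, then
\[
\Phi_k(P(K))=\Phi_k(P(O))+2^v\,\Phi_{k-v}(K).
\]
\end{proposition}

\begin{proof}
Let $\eta\subset S^3\smallsetminus P(O)$ be the axis of the pattern. The pair $(S^3,P(K))$ is obtained by replacing $\nu(\eta)$ with $E(K)$, so that the meridian of $K$ goes to the longitude of $\eta$ and vice versa.

Let $Z_0$ be the $2$-handle cobordism from $S^3$ to $S^3_0(K)$, and let $D\subset Z_0$ be the core disk, with boundary $K\subset S^3$. Glue the surgery solid torus in $S^3_0(K)$ to $\nu(\eta)\times\{1\}\subset S^3\times[0,1]$, using the identification above. We obtain a cobordism
\[
Z\colon (S^3,P(O))\sqcup(S^3,K)\longrightarrow (S^3,P(K)),
\]
which contains the annulus $C=P(O)\times[0,1]$ and the disk $D$. It is simply connected. Its second homology is generated by two classes of square zero: a capped Seifert surface for $K$, and the union of the cocore with a disk bounded by $\eta$. Hence $Z$ is spin.

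Let $\phi\in H^1(Z\smallsetminus(C\cup D);\Z)$ be the class which takes the value $1$ on the meridian of $C$ and $\omega$ on the meridian of $D$. Its reduction modulo $n=2^k$ defines a branched cover $\pi\colon\widetilde Z\to Z$, with branching index $n$ along $C$ and $n'=2^{k-v}$ along $D$. This is a cobordism
\[
\widetilde Z\colon\ \Sigma_n(P(O))\ \sqcup\ \coprod_{i=1}^{2^v}\Sigma_{n'}(K)\longrightarrow\Sigma_n(P(K)).
\]
The involution $\tau$ restricts to the deck transformation of order two on each boundary component.

The manifold $\widetilde Z$ consists of $\Sigma_n(P(O))\times[0,1]$ and $2^v$ copies of $\widetilde Z_0$, each attached along one solid torus. Here $\widetilde Z_0$ is the trace of the Seifert-framed surgery on the lift of $K$ to $\Sigma_{n'}(K)$. The Mayer-Vietoris sequence gives $H_1(\widetilde Z;\F)=0$ and an exact sequence
\[
0\to \bigoplus_{i=1}^{2^v} H_2(\widetilde Z_0;\Q)\to H_2(\widetilde Z;\Q)\to\bigoplus_{i=1}^{2^v} H_1(S^1\times D^2;\Q)\to 0.
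\]
The involution fixes each core disk and rotates each solid torus. So it acts trivially on the outer terms, and hence on $H_2(\widetilde Z;\Q)$. The first term is a half-dimensional isotropic subspace for a nondegenerate form, so $\sigma(\widetilde Z)=0$.

Finally, pull back the spin structure of $Z$ to the complement of the ramification locus. Since $n$ and $n'$ are even, it extends across no component of that locus. The integral class $\pi^*\phi/n$ takes the odd values $1$ and $\omega/2^v$ on the meridians of these components. Twisting by its mod $2$ reduction gives a spin structure that extends to $\widetilde Z$. Both inequalities of Proposition~\ref{prop:cobordism} now apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Recall that $\delta\circ\Phi_k=2\delta_R^{(k)}$. If $v<k$, apply $\delta$ to Proposition~\ref{prop:satellite}. If $v\geq k$, apply $\delta$ to Theorem~\ref{thm:comparison} and use Lemma~\ref{lem:delta}. When $v=k$, the integers $a_\pm$ are odd, and both bounds equal $-2^kV_0(K)$. When $v>k$, they are even. Since $(p+q)/2p$ is not an integer, we can choose $a_\pm/b_\pm$ so close to $q/p$ that both bounds equal $-2^kV_{\lfloor (p+q)/2p\rfloor}(K)$.
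\end{proof}

\section{Applications to concordance}\label{sec:concordance}

To apply Corollary~\ref{cor:arf}, we need to know that $V_0(-K)=0$. For this we use two standard properties of the concordance invariant $V_0$.

\begin{lemma}\label{lem:V0}
\begin{enumerate}
\item[(a)] If $J$ has finite order in $\cC$ and $V_0(J)=0$, then $V_0(-J)=0$.
\item[(b)] If $P$ is a pattern with nonzero winding number and $P(O)$ is slice, then $V_0(P(K))=V_0(K)$ and $V_0(-P(K))=V_0(-K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $-J$ is concordant to a positive multiple of $J$, and that $V_0$ is nonnegative and subadditive \cite[Proposition 6.1]{BCG}.

For (b), the manifolds $S^3_0(P(K))$ and $S^3_0(K)$ are rational homology cobordant \cite[Theorem 2.1]{CFHH}. The intersection form of the cobordism vanishes, so it carries a $\SpinC$-structure with torsion first Chern class. Hence the two manifolds have the same correction terms $d_{\pm1/2}$; see \cite[Section 9]{OS} and \cite{LR}. By \cite[Proposition 4.12]{OS}, these are $d_{\pm1/2}(S^3_0(K))=\pm(\frac12-2V_0(\pm K))$.
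\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:satellite}]
By taking mirrors, we may assume $q>0$. Suppose that
\[
J=P(K_{p,q})\mathbin{\#}-P(T_{p,q})
\]
has finite order $N$. Let $2^k$ and $2^v$ be the largest powers of two dividing $p$ and the winding number of $P$, respectively. Choose odd positive integers $a,b$ with $pa-qb=1$. Proposition~\ref{prop:satellite} and Theorem~\ref{thm:comparison} give
\[
0=N\,\Phi_{k+v}(J)=2^vN\bigl(\Phi_k(K_{p,q})-\Phi_k(T_{p,q})\bigr)\leq 2^{k+v}N\,y_{a/b}(K).
\]
Applying $\delta$ and Lemma~\ref{lem:delta}, we find that $V_0(K)=0$.

The knot $J$ is the satellite of $K$ for a pattern of nonzero winding number that takes the unknot to a slice knot. By Lemma~\ref{lem:V0}, we obtain in turn $V_0(J)=0$, $V_0(-J)=0$, and $V_0(-K)=0$. Corollary~\ref{cor:arf} now gives $\Arf(K)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
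Let $J$ be the iterated cable, and suppose that it has finite order. Then Hom's invariant $\varepsilon(J)$ vanishes. By \cite[Theorem 2]{Hom}, a $(p,q)$-cable can only have $\varepsilon=0$ if its companion has $\varepsilon=0$ and $q=\pm1$. Hence $q_i=\pm1$ for all $i$.

A $(p,\pm1)$-cable with $p$ odd has the same determinant as its companion, and so the same Arf invariant. If all $p_i$ are odd, then $\Arf(J)=1$ and $J$ is not slice. Otherwise, let $p_i$ be the first even one. Then $J=P(K'_{p_i,\pm1})$, where $\Arf(K')=1$ and $P$ is a pattern of nonzero winding number with $P(O)=O$. This contradicts Theorem~\ref{thm:satellite}.
\end{proof}

\begin{remark}\label{rem:beyond}
The argument gives more than the vanishing of the Arf invariant. For example, if $K$ is any knot such that $K_{2,1}$ has finite order, then it shows that $[S^3_1(K)]=0$ in $\Loc$, and therefore $\beta(S^3_1(K))=0$.
\end{remark}

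By varying $k$, we can also show that cabling turns any torsion class of Arf invariant one into a subgroup of infinite rank.

\begin{corollary}\label{cor:independent}
Let $K$ have finite order in $\cC$ and $\Arf(K)=1$. If $p_1,p_2,\dots$ are positive even integers with distinct $2$-adic valuations, then the knots $K_{p_i,1}$ are linearly independent in $\cC$.
\end{corollary}

\begin{proof}
Suppose there is a nontrivial relation. Among the $p_i$ that appear in it, let $p$ be the one with the largest valuation $k$. For any other $p_i$ that appears, with valuation $v<k$, the class $\Phi_k(K_{p_i,1})=2^v\Phi_{k-v}(K)$ is torsion. Therefore $\Phi_k(K_{p,1})$ is torsion. Theorem~\ref{thm:comparison} gives $0\leq N\,y_{1/(p-1)}(K)$ for some $N\geq1$. It follows that $V_0(K)=0$, and then $V_0(-K)=0$ by Lemma~\ref{lem:V0}(a). This contradicts Corollary~\ref{cor:arf}.
\end{proof}

\section{Examples}\label{sec:examples}

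\begin{example}
Let $K$ be the figure-eight knot. We have $V_0(\pm K)=0$, so $\delta_R(K_{2,1})=0$ by Theorem~\ref{thm:formula}. On the other hand, $S^3_1(K)=\Sigma(2,3,7)$ has $\beta=-1$, and
\[
\Phi_1(K_{2,1})\leq 2\,[\Sigma(2,3,7)]<0.
\]
This recovers the main theorem of \cite{DKMPS}. It also shows that the numerical invariants in Theorem~\ref{thm:formula} do not capture the whole obstruction.
\end{example}

\begin{example}
Let $K$ be a fibered negative amphichiral knot with irreducible Alexander polynomial. Miyazaki proved that the cables $K_{2m,1}$ are not ribbon \cite[Theorem 8.6]{Miyazaki}, so a slice one would disprove the slice-ribbon conjecture. Recall that $\Arf(K)=1$ exactly when $\det(K)\equiv\pm3\pmod 8$. For every such $K$ and every $m\geq 1$, Theorem~\ref{thm:main} shows that $K_{2m,1}$ is not slice. Since $K$ has order two, Corollary~\ref{cor:independent} shows moreover that the knots $K_{2^k,1}$, $k\geq 1$, are linearly independent.
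\end{example}

\begin{example}
Let $K$ be the right-handed trefoil, which has $V_0=1$ and $V_i=0$ for $i>0$. For odd $q>0$, Theorems~\ref{thm:formula} and~\ref{thm:comparison} give
\[
\delta_R(K_{2,q})=\frac{q-1}{16}-1,\qquad
\delta_R(K_{4,q})-\delta_R(T_{4,q})=
\begin{cases}
-1&\text{if } q=1,3,\\
0&\text{if } q\geq5.
\end{cases}
\]
The two families behave differently because the double branched covers induce different spin structures on the lifts of $E(K)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{ACMPS} P.~Aceto, N.~A. Castro, M.~Miller, J.~Park, and A.~Stipsicz, \emph{Slice obstructions from genus bounds in definite 4-manifolds}, arXiv:2303.10587.

\bibitem{BCG} J.~Bodn\'ar, D.~Celoria, and M.~Golla, \emph{A note on cobordisms of algebraic knots}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{CFHH} T.~D. Cochran, B.~D. Franklin, M.~Hedden, and P.~D. Horn, \emph{Knot concordance and homology cobordism}, Proc. Amer. Math. Soc. \textbf{141} (2013).

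\bibitem{DKMPS} I.~Dai, S.~Kang, A.~Mallick, J.~Park, and M.~Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. \textbf{238} (2024).

\bibitem{DSS} I.~Dai, H.~Sasahira, and M.~Stoffregen, \emph{Lattice homology and Seiberg-Witten-Floer spectra}, arXiv:2309.01253.

\bibitem{GM} G.~Guth and C.~Manolescu, \emph{Real Heegaard Floer homology}, arXiv:2504.09034.

\bibitem{Hakamada} E.~Hakamada, \emph{On intersection forms of spin $4$-manifolds with AR homology sphere boundary}, arXiv:2609.35931.

\bibitem{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. \textbf{166} (2017).

\bibitem{Hom} J.~Hom, \emph{Bordered Heegaard Floer homology and the tau-invariant of cable knots}, J. Topol. \textbf{7} (2014).

\bibitem{HKPS} J.~Hom, S.~Kang, J.~Park, and M.~Stoffregen, \emph{Linear independence of rationally slice knots}, Geom. Topol. \textbf{26} (2022).

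\bibitem{KP} S.~Kang and J.~Park, \emph{Torsion in the knot concordance group and cabling}, arXiv:2207.11870.

\bibitem{KPT1} S.~Kang, J.~Park, and M.~Taniguchi, \emph{Cables of the figure-eight knot via real Fr{\o}yshov invariants}, Geom. Topol. \textbf{30} (2026).

\bibitem{KPT2} S.~Kang, J.~Park, and M.~Taniguchi, \emph{Smooth concordance of cables of the figure-eight knot}, arXiv:2505.03720.

\bibitem{KPT3} S.~Kang, J.~Park, and M.~Taniguchi, \emph{$\widetilde H$-cobordisms, infinite cyclic covers, and real Seiberg-Witten theory}, arXiv:2609.18043.

\bibitem{Khandhawit} T.~Khandhawit, \emph{A new gauge slice for the relative Bauer-Furuta invariants}, Geom. Topol. \textbf{19} (2015).

\bibitem{KLS} T.~Khandhawit, J.~Lin, and H.~Sasahira, \emph{Unfolded Seiberg-Witten Floer spectra, II: Relative invariants and the gluing theorem}, J. Differential Geom. \textbf{124} (2023).

\bibitem{Kirby} R.~C. Kirby, \emph{The topology of 4-manifolds}, Lecture Notes in Math., vol. 1374, Springer, 1989.

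\bibitem{KMT1} H.~Konno, J.~Miyazawa, and M.~Taniguchi, \emph{Involutions, knots, and Floer K-theory}, Compos. Math. (2025).

\bibitem{KMT2} H.~Konno, J.~Miyazawa, and M.~Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. \textbf{17} (2024).

\bibitem{LR} A.~S. Levine and D.~Ruberman, \emph{Generalized Heegaard Floer correction terms}, Proceedings of the G\"okova Geometry-Topology Conference 2013.

\bibitem{Li} J.~Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10768.

\bibitem{LM} T.~Lidman and C.~Manolescu, \emph{The equivalence of two Seiberg-Witten Floer homologies}, Ast\'erisque \textbf{399} (2018).

\bibitem{LO} R.~Lipshitz and P.~Ozsv\'ath, \emph{Real bordered Floer homology}, arXiv:2604.20565.

\bibitem{Man03} C.~Manolescu, \emph{Seiberg-Witten-Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem{Man07} C.~Manolescu, \emph{A gluing theorem for the relative Bauer-Furuta invariants}, J. Differential Geom. \textbf{76} (2007).

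\bibitem{Man16} C.~Manolescu, \emph{Pin(2)-equivariant Seiberg-Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{Miyazaki} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).

\bibitem{Miyazawa} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem{MPT} J.~Miyazawa, J.~Park, and M.~Taniguchi, \emph{A satellite formula for real Seiberg-Witten Floer homotopy types}, arXiv:2504.03270.

\bibitem{Neumann} W.~D. Neumann, \emph{An invariant of plumbed homology spheres}, Topology Symposium, Siegen 1979, Lecture Notes in Math., vol. 788, Springer, 1980.

\bibitem{NW} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015).

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

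\bibitem{Stipsicz} A.~I. Stipsicz, \emph{On the $\overline\mu$-invariant of rational surface singularities}, Proc. Amer. Math. Soc. \textbf{136} (2008).

\bibitem{Stoffregen} M.~Stoffregen, \emph{A remark on Pin(2)-equivariant Floer homology}, Michigan Math. J. \textbf{66} (2017).

\bibitem{Ue} M.~Ue, \emph{The Fukumoto-Furuta and the Ozsv\'ath-Szab\'o invariants for spherical 3-manifolds}, Banach Center Publ. \textbf{85} (2009).

\end{thebibliography}

\end{document}
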